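\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{Kato Smoothing and Control of Eigenfunctions on Hyperbolic Manifolds without Geometric Control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on a compact hyperbolic manifold of any dimension every nonzero damping forces the Kato smoothing effect, up to a logarithm. This follows from an estimate which also shows that all semiclassical measures have full support and that every nonempty open set controls the Schr\"odinger equation. The same method gives an essential spectral gap for every convex cocompact hyperbolic manifold.
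\end{abstract}

\tableofcontents

\section{Introduction and results}

We study smoothing and control for the Schr\"odinger equation when many rays never reach the region where one acts. We first review how the known results depend on the geometry.

In $\R^d$, solutions with $L^2$ data gain half a derivative, locally in space and on average in time. This is the Kato smoothing effect. It persists for non-trapping metrics (Doi \cite{doi}) and outside non-trapping obstacles (Burq, G\'erard and Tzvetkov \cite{bgt}). A single trapped ray destroys it \cite{doi,burq}.

To restore smoothing, Aloui \cite{aloui} added a damping term of order one, localized by a function $a$. Aloui, Khenissi and Robbiano \cite{akr} proved the full Kato effect for this regularized equation when every trapped ray meets $\{a\neq0\}$. This is a form of the geometric control condition of Bardos, Lebeau and Rauch \cite{blr}, which also gives exact controllability of the Schr\"odinger equation (Lebeau \cite{lebeau}).

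If the uncontrolled rays are unstable, one expects only a small loss. Burq \cite{burq} and Aloui, Khenissi and Vodev \cite{akv} confirmed this for suitable unions of convex obstacles. Anantharaman and Rivi\`ere \cite{ar} obtained controllability in negative curvature. In all these works the set of uncontrolled rays has to be thin.

In dimension two thinness is not needed. Using their fractal uncertainty principle and a reduction of Dyatlov and Zahl \cite{dz}, Bourgain and Dyatlov \cite{bd} proved that every convex cocompact hyperbolic surface has an essential spectral gap. Dyatlov and Jin \cite{dj} then showed that on a compact hyperbolic surface any nonempty open set controls the eigenfunctions, and Jin \cite{jin} deduced controllability. Variable curvature was treated in \cite{djn}.

In higher dimensions the uncertainty principle fails for general porous sets: the Fourier transform of the measure on a line in $\R^2$ is the measure on another line. Cohen \cite{cohen} proved it when one of the two sets is porous along every line. Following Athreya, Dyatlov and Miller \cite{adm}, Kim and Miller \cite{km} combined this with Ratner's theory. They showed that the support of a semiclassical measure on a compact hyperbolic manifold contains the cosphere bundle of a compact totally geodesic submanifold of dimension at least two. This gives full support when there is no proper submanifold of this kind. Many hyperbolic manifolds do contain such submanifolds, and these produce exactly the lines that Cohen's theorem excludes.

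This leaves the following question. Does every nonempty open set force smoothing and control on every compact hyperbolic manifold?

We show that it does. The new point is that the lines in question are pieces of round spheres. Each sphere is curved at the scale where it first appears, and this curvature pays for all the finer scales at which it looks flat.

Let $M=\Gamma\backslash\HH^{n+1}$, $n\ge2$, be a connected hyperbolic manifold. We set
\[
P=-\Delta,\qquad \Lambda=(1+P)^{1/2},\qquad \ell=\log(1+\Lambda),\qquad D_t=-i\partial_t .
\]
For $M$ compact and $a\in C^\infty(M;\R)$, the regularized equation is
\begin{equation}\label{eq:reg}
(D_t+P)u-ia\Lambda au=f\ \text{ in }(0,+\infty)\times M,\qquad u_{|t=0}=u_0 .
\end{equation}
Norms without a subscript are $L^2$ norms or operator norms on $L^2$.

\begin{theorem}\label{A}
Let $M$ be compact, $a\not\equiv0$, $T>0$ and $\alpha\in\R$. There is $C>0$ such that for all smooth $u_0,f$ the solution of \eqref{eq:reg} satisfies
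\[
\int_0^T\|\Lambda^{\alpha+1/2}\ell^{-1}u\|^2dt+\sup_{[0,T]}\|\Lambda^\alpha u\|^2
\le C\Big(\|\Lambda^\alpha u_0\|^2+\int_0^T\|\Lambda^{\alpha-1/2}\ell f\|^2dt\Big).
\]
Moreover,
\begin{equation}\label{eq:obs}
\|u_0\|^2\le C\int_0^T\|ae^{-itP}u_0\|^2dt .
\end{equation}
\end{theorem}

This is a consequence of our main result, in which $\Op_h$ is a semiclassical quantization.

\begin{theorem}\label{B}
Let $M$ be compact, and let $b\in C_0^\infty(T^*M)$ not vanish identically on $S^*M$. There are $C,h_0>0$ such that for $0<h<h_0$ and $u\in H^2(M)$,
\begin{equation}\label{eq:main}
\|u\|\le C\|\Op_h(b)u\|+\frac{C\log(1/h)}{h}\|(h^2P-1)u\| .
\end{equation}
\end{theorem}

The counterpart of an exterior domain is a noncompact convex cocompact manifold. Its resonances are the poles of the meromorphic continuation of $R(\lambda)=(P-n^2/4-\lambda^2)^{-1}$ from the upper half-plane.

\begin{theorem}\label{C}
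Let $M$ be convex cocompact and noncompact. There is $\beta>0$ such that only finitely many resonances lie in $\{\operatorname{Im}\lambda\ge-\beta\}$. For $\chi\in C_0^\infty(M)$ and $\varepsilon>0$,
\[
\|\chi R(\lambda)\chi\|\le C|\lambda|^{-1+2|\operatorname{Im}\lambda|+\varepsilon},\qquad -\beta\le\operatorname{Im}\lambda\le0,\quad |\operatorname{Re}\lambda|\gg1 .
\]
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item By Theorem \ref{B}, every semiclassical measure on $M$ has support equal to $S^*M$. With unique continuation for the low eigenvalues, we get $\|u\|_{L^2(\omega)}\ge c_\omega\|u\|$ for all eigenfunctions $u$ and every nonempty open set $\omega$.
\item By duality, \eqref{eq:obs} gives exact controllability from any nonempty open set in any time. Iterating the first estimate of Theorem \ref{A} shows that solutions of \eqref{eq:reg} with $f=0$ and $u_0\in L^2$ are $C^\infty$ for $t>0$.
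\item Theorem \ref{C} assumes nothing on the limit set. It proves, for convex cocompact hyperbolic manifolds, the conjecture in \cite{zworski} that hyperbolic trapping always gives a gap.
\item We do not claim that the power of $\ell$ is optimal. Constant curvature is used in an essential way.
\end{enumerate}
\end{remark}

Section \ref{proofs} contains the proofs of the three theorems. Four lemmas used there are proved in Appendix \ref{appendix}.

\section{Proofs}\label{proofs}

The plan is as follows. We reduce Theorem \ref{A} to Theorem \ref{B}, and then, as in \cite{dz,dj}, Theorems \ref{B} and \ref{C} to an uncertainty principle. In it, one set is porous, and the other has holes along all lines except near a sparse family of spheres. At the scales where these holes exist, we use propagation of smallness. At the other scales we use the decay of spherical averages of Fourier transforms. A product inequality multiplies the gains. Finally, the rigidity of unipotent flows shows that the sets coming from $M$ have the required structure.

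We write $E(\varepsilon)$ for the open $\varepsilon$-neighborhood of a set $E$.

\subsection{Reduction to a stationary estimate}

\begin{proof}[Proof of Theorem \ref{A}, assuming Theorem \ref{B}]
We pass to time-dependent estimates as in \cite{bz}. Let $h$ be small, $L=\log(1/h)$, and let $v$ have spectrum in $\{1/2\le h^2P\le4\}$. Then
\[
\|v\|\lesssim\|av\|+hL\|(P-\tau)v\|,\qquad\tau\in\R .
\]
For $h^2\tau\in[1/4,8]$ this is \eqref{eq:main}, with parameter $\tau^{-1/2}$ and with $b$ equal to $a$ times a cutoff in $|\xi|$. For other $\tau$ it follows from the spectral theorem.

Apply this to the Fourier transform in time of $\chi(t/\delta)e^{-itP}v$, where $0\neq\chi\in C_0^\infty(0,1)$ and $\delta=C_1hL$. For $C_1$ large the term containing $\chi'$ is absorbed, so
\[
\delta\|v\|^2\lesssim\int_0^\delta\|ae^{-itP}v\|^2dt .
\]
Let $u_h=\psi(h^2P)u$, $h=2^{-j}$, be a Littlewood--Paley piece of a smooth function $u(t,x)$. Cut $[0,T]$ into intervals of length between $\delta$ and $2\delta$, and use Duhamel's formula on each. With norms in $L^2([0,T]\times M)$, we obtain
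\begin{equation}\label{eq:dyadic}
\|u_h\|^2\lesssim\|au_h\|^2+h^2L^2\|(D_t+P)u_h\|^2 .
\end{equation}
We multiply by $h^{-1}L^{-2}$ and sum. Since $[a,\psi(h^2P)]=O(h)$,
\begin{equation}\label{eq:summed}
\|\Lambda^{1/2}\ell^{-1}u\|\lesssim\|\Lambda^{1/2}au\|+\|\Lambda^{-1/2}(D_t+P)u\|+\|u\| .
\end{equation}

If $u$ solves \eqref{eq:reg}, then $w=\Lambda^\alpha u$ solves the same equation with right-hand side $\Lambda^\alpha f+Qw$, where $Q$ has order zero. The energy identity and Gronwall's lemma give
\[
\sup_{[0,T]}\|w(t)\|^2+\|\Lambda^{1/2}aw\|^2\lesssim\|w(0)\|^2+\|\Lambda^{\alpha-1/2}\ell f\|\,\|\Lambda^{1/2}\ell^{-1}w\| .
\]
Also $\|\Lambda^{-1/2}a\Lambda aw\|\lesssim\|\Lambda^{1/2}aw\|$. Inserting these bounds in \eqref{eq:summed} for $w$ proves the first estimate.

For $u=e^{-itP}u_0$, summing \eqref{eq:dyadic} without weights gives \eqref{eq:obs} with an extra term $C\|u_0\|^2_{H^{-1/2}}$. The uniqueness-compactness argument of \cite{blr} removes it, because no eigenfunction vanishes on an open set.
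\end{proof}

\subsection{Reduction to an uncertainty principle}

A \emph{sphere} will mean a round sphere in $\R^n$ of dimension between $1$ and $n-1$, or an affine subspace of such a dimension. In the second case its radius is $+\infty$.

\begin{definition}
Let $0<h\le1$. A set $X\subset\R^n$ is \emph{porous down to $h$}, with constant $\nu>0$, if every ball of radius $r\in[h,1]$ contains a ball of radius $\nu r$ disjoint from $X$.

A set $Y\subset\R^n$ is \emph{admissible down to $h$}, with positive constants $A$ and $(\nu_m)_{m\ge1}$, if there is a family $\cS$ of spheres with the following properties.
\begin{itemize}
\item[(S1)] Every ball of radius $r>0$ meets at most $A$ spheres of $\cS$ of radius $\ge r$.
\item[(S2)] Let $m\ge1$, $y\in Y$, $r\in[h,1]$, and suppose that $B(y,r)$ meets no sphere of $\cS$ of radius $\ge2^mr$. Then for every unit vector $e$ there is $|t|\le1/\nu_m$ with $B(y+rte,\nu_mr)\cap Y=\emptyset$.
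\end{itemize}
We call $n,\nu,A,(\nu_m)$ the \emph{data}.
\end{definition}

Both properties pass to subsets and translates. They pass to the dilate by $2^a\ge1$, with $2^ah$ in place of $h$.

For $\chi\in C_0^\infty(\R^{2n}\setminus\{x=y\})$, put
\[
\cB_hg(x)=h^{-n/2}\int e^{i\phi(x,y)/h}\chi(x,y)g(y)\,dy,\qquad\phi(x,y)=2\log|x-y| .
\]

\begin{theorem}\label{FUP}
There is $\beta>0$, depending only on the data, such that the following holds. If $0<h\le h_1\le1$, and $X,Y\subset B(0,1)$ are respectively porous and admissible down to $h_1$, then
\[
\|1_{X(h_1)}\cB_h1_{Y(h_1)}\|\le C(h_1/h)^{2n}h^\beta ,
\]
where $C$ depends only on the data and $\chi$.
\end{theorem}

We use the upper half-space model of $\HH^{n+1}$ and identify $SM$ with $S^*M$. Let $\varphi_t$ be the geodesic flow, extended homogeneously to $T^*M\setminus0$. Let $v^\pm$ be the forward and backward endpoints of $v\in S\HH^{n+1}$.

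\begin{proposition}\label{geom}
{\rm(i)} Let $M$ be compact and let $\cU_1,\cU_2\subset SM$ be open and nonempty. Every point of $SM$ has a neighborhood $W$, lifted to a half-space model so that $v^\pm\in B(0,1)$ on $W$, with the following property. For all $T\ge1$ and $w\in\{1,2\}^T$, the sets
\[
Y_w^\pm=\{v^\pm:\ v\in W,\ \varphi_{\pm j}(v)\notin\cU_{w_j}\text{ for }1\le j\le T\}
\]
are porous and admissible down to $\min(1,Ce^{-T})$. All constants are independent of $T$ and $w$.

{\rm(ii)} Let $M$ be convex cocompact and noncompact, with limit set $\Lambda_\Gamma\subset B(0,1)$. Then $\Lambda_\Gamma$ is porous and admissible down to every $h>0$, with constants independent of $h$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{C}, assuming Theorem \ref{FUP} and Proposition \ref{geom}]
Theorem 3 of \cite{dz} states the following. Suppose that for every $\varepsilon>0$ there is $\varrho<1$ such that
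\[
\|1_{\Lambda_\Gamma(C_1h^\varrho)}\cB_h1_{\Lambda_\Gamma(C_1h^\varrho)}\|=O(h^{\beta-\varepsilon})
\]
for all $C_1$ and $\chi$. Then the conclusions of Theorem \ref{C} hold with any smaller positive number in place of $\beta$. (The operator is written there on $S^n$. Stereographic projection only changes the amplitude and multiplies by unimodular functions of $x$ and of $y$.) The hypothesis follows from Theorem \ref{FUP} and Proposition \ref{geom}(ii).
\end{proof}

For Theorem \ref{B} we need the calculus constructed in all dimensions in \cite[Sections 3 and 4]{dz}; see also \cite[Section 5 and Appendix]{dj} and \cite{km}. Fix $\varrho\in(0,1)$. Let $S_+$, resp.\ $S_-$, be the class of bounded symbols supported in $\{1/4<|\xi|<4\}$ for which derivatives along the weak stable, resp.\ weak unstable, foliation cost $O(1)$, and all other derivatives cost $O(h^{-\varrho})$. There are quantizations $\Op^\pm$ with the following properties.
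\begin{itemize}
\item[(Q1)] For $c,c'\in S_\pm$, $\Op^\pm(c)$ is uniformly bounded and $\Op^\pm(c)\Op^\pm(c')=\Op^\pm(cc')+o(1)$ in norm.
\item[(Q2)] If $c\in C_0^\infty(\{1/4<|\xi|<4\})$ does not depend on $h$, then, uniformly for $0\le\pm t\le\varrho\log(1/h)$, we have $c\circ\varphi_t\in S_\pm$ and
\[
e^{it\sqrt P}\Op_h(c)e^{-it\sqrt P}=\Op^\pm(c\circ\varphi_t)+o(1).
\]
\item[(Q3)] Let $c_\pm\in S_\pm$ be supported in the cone over a small lifted set $W$ as above. Let $Y$ be the set of forward endpoints of $\supp c_+$, and $X$ the set of backward endpoints of $\supp c_-$. Then, for some $\chi$ depending on $W$,
\[
\|\Op^+(c_+)\Op^-(c_-)\|\le C\sup_{1/4\le\lambda\le4}\|1_{X(Ch^\varrho)}\cB_{h/\lambda}1_{Y(Ch^\varrho)}\|+O(h^\infty).
\]
\end{itemize}
Property (Q3) comes from conjugating by Fourier integral operators which straighten the two foliations. On $\{|\xi|=\lambda\}$, the transition between them is $\cB_{h/\lambda}$.

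\begin{proof}[Proof of Theorem \ref{B}, assuming Theorem \ref{FUP} and Proposition \ref{geom}]
This is a variant of the argument of \cite{dj}. Choose $\psi=\psi(|\xi|)$ supported near $1$ and equal to $1$ near $1$. Choose $q$ homogeneous of degree zero, with $0\le q\le1$, $\supp(\psi q)\subset\{b\ne0\}$, and $q=1$ on a small open ball $\cU_1\subset S^*M$. Let $\cU_2$ be a ball disjoint from $\cU_1$.

Let $T=\lfloor\varrho\log(1/h)\rfloor$ and $0<\kappa<1/2$. Let $\theta\in C_0^\infty(-\kappa,\kappa)$ equal $1$ near $0$, and set
\[
q_\pm=\frac1T\sum_{j=1}^Tq\circ\varphi_{\pm j},\qquad c_\pm=\psi\,\theta(q_\pm)\in S_\pm,\qquad C_\pm=\Op^\pm(c_\pm).
\]
Since $(1-\theta(s))/s$ is smooth, $\psi-c_\pm$ is the product of $\psi q_\pm$ and a symbol in $S_\pm$. By (Q1) and (Q2),
\[
\|(\Op_h(\psi)-C_\pm)u\|\lesssim\max_{|j|\le T}\|\Op_h(\psi q)e^{-ij\sqrt P}u\|+o(1)\|u\| .
\]
We have $\|e^{-ij\sqrt P}u-e^{-ij/h}u\|\le Th^{-1}\|(h^2P-1)u\|$. By ellipticity, $\|(1-C_\pm)u\|$ is therefore bounded by the right-hand side of \eqref{eq:main} plus $o(1)\|u\|$. As
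\[
u=C_+C_-u+(1-C_+)u+C_+(1-C_-)u,
\]
it remains to prove that $\|C_+C_-\|\to0$.

By a fixed partition of unity we may replace $c_\pm$ by symbols supported over one set $W$ of Proposition \ref{geom}(i). A point of $\supp c_\pm$ visits $\cU_1$ at no more than $\kappa T$ of the times $\pm1,\dots,\pm T$, and at those times it avoids $\cU_2$. So its endpoint belongs to some $Y_w^\pm$, where $w$ has at most $\kappa T$ letters equal to $2$. There are at most $h^{-H(\kappa)}$ such words, with $H(\kappa)\to0$ as $\kappa\to0$. Now (Q3) and Theorem \ref{FUP} give
\[
\|C_+C_-\|\lesssim h^{\beta-2n(1-\varrho)-2H(\kappa)}+o(1).
\]
Since $\beta$ depends neither on $\varrho$ nor on $\kappa$, we can make the exponent positive.
\end{proof}

\subsection{Propagation of smallness}

For a tempered distribution $f$ on $\R^n$, let $\|f\|_*=\|\langle x\rangle^{-n}f\|_{H^{-n}}$, and let $\|f\|_r$ be its norm in $H^{-n}(B(0,r))$. Let $G_R(x)=(R/2\pi)^{n/2}e^{-R|x|^2/2}$. We say that $f$ has \emph{$\sigma$-holes at scale $R$} if for every unit vector $e$ there is $|t|\le1/\sigma$ such that $\hat f=0$ on $B(Rte,\sigma R)$.

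The next lemma is a quantitative form of the proof of Kashiwara's watermelon theorem given by Sj\"ostrand \cite{sjostrand}. It takes the place of the Beurling--Malliavin multipliers of \cite{bd,cohen}.

\begin{lemma}\label{step}
Let $0<\sigma\le1$ and $0<r_0\le1\le r_1$. There are $c,R_0>0$ such that the following holds for $R\ge R_0$ and $r\in[r_0,r_1]$. If $\|f\|_*\le1$, $\|f\|_r\le e^{-R}$, and $f$ has $\sigma$-holes at scale $R$, then
\[
|G_R*f|\le e^{-cR}\quad\text{on }B(0,r+c).
\]
\end{lemma}

\begin{proof}
Fix a unit vector $e$, and let $t$ be as in the definition of the holes. Consider the entire function of $\zeta=s+i\tau$
\[
F(\zeta)=e^{R\zeta^2/2}(G_R*f)((r-\zeta)e),
\]
in the region $|s|\le r_0$, $|\tau|\le2+1/\sigma$. Up to a unimodular factor, $e^{-Rs^2/2}F(\zeta)$ is the pairing of $f$ with
\[
g(x)=G_R(x-(r-s)e)\,e^{-iR\tau e\cdot x}.
\]
For $R$ large we have three bounds.
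\begin{itemize}
\item $|F|\le R^Ce^{Rs^2/2}$ throughout the region, since $\|f\|_*\le1$.
\item $|F|\le R^C$ for $0\le s\le r_0$. To see this, split $g$ with a cutoff supported in $B(0,r)$ and equal to $1$ on $B(0,r-1/R)$. The inner part contributes at most $R^Ce^{-R}$ to the pairing. The outer part is supported at distance at least $s-1/R$ from the center of $g$, and contributes at most $R^Ce^{-Rs^2/2}$.
\item $|F(i\tau)|\le R^Ce^{-\sigma^2R/32}$ for $|\tau-t|\le\sigma/2$. Here $\hat f$ is tested against a function of modulus $e^{-|\xi-R\tau e|^2/2R}$. Because of the hole, this function can be smoothly cut off to $|\xi-R\tau e|\ge\sigma R/4$.
\end{itemize}
So the subharmonic function $U=R^{-1}\log(R^{-C}|F|)$ is nonpositive on the rectangle $0\le s\le r_0$, $|\tau|\le2+1/\sigma$. It is at most $-\sigma^2/32$ on an interval of length $\sigma$ in the left side of this rectangle. Comparison with the harmonic measure of that interval, and Hopf's lemma, give $U\le-c_1s$ for $s\ge0$, $|\zeta|\le r_0/2$. For $s\le0$ we have $U\le s^2/2$.

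If $|\zeta|\le\varepsilon^2$, the mean of $U$ on the circle of radius $\varepsilon$ about $\zeta$ is thus at most $-c_1\varepsilon/\pi+O(\varepsilon^2)$. Fixing $\varepsilon$ small, we get $U(\zeta)\le-c_2<0$. Taking $\zeta$ real and varying $e$, we obtain $|G_R*f(x)|\le R^Ce^{-c_2R}$ for $\big||x|-r\big|\le\varepsilon^2$. For $|x|\le r-\varepsilon^2$, the splitting used above gives the bound $R^C(e^{-R}+e^{-R\varepsilon^4/2})$.
\end{proof}

\begin{corollary}\label{iterate}
Let $\sigma,r_0,r_1$ be as above and $\varepsilon>0$. There are $J,C$ and a set $\mathcal R$ of $2J$ powers of two, all at least $4/\sigma$, with the following property. If $f$ has $\sigma$-holes at $J$ of the scales in $\mathcal R$, and $G$ is the convolution of the corresponding $G_R$, then
\[
\sup_{B(0,r_1)}|G*f|\le\varepsilon\|f\|_*+C\|f\|_{r_0}.
\]
\end{corollary}

\begin{proof}
Take $J\ge r_1/c$. Choose $\mathcal R$ with $\min\mathcal R$ large, and with ratios of consecutive elements at least $2/c$. Convolution with a Gaussian of variance at most $1$ preserves holes, and has norm at most some $C_0$ for $\|\cdot\|_*$. Normalize $\|f\|_*=1/C_0$.

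If $\|f\|_{r_0}>e^{-\max\mathcal R}$, the estimate holds for $C$ large. Otherwise, apply Lemma \ref{step} successively at the $J$ given scales, in decreasing order. The conclusion of each step implies the smallness required at the next one, on a ball whose radius grows by $c$ until it reaches $r_1$. In the end $|G*f|\le e^{-c\min\mathcal R}\le\varepsilon/C_0$ on $B(0,r_1)$.
\end{proof}

\subsection{The gain on a block of scales}

Let $\mathcal F_N$ be the unitary operator with kernel $(2^N/2\pi)^{n/2}e^{i2^Nx\cdot y}$. For $X,Y\subset\R^n$, put
\[
r_N(X,Y)=\sup\|1_{X(2^{-N})\cap B}\,\mathcal F_N\,1_{Y(2^{-N})\cap B'}\|\le1,
\]
the supremum being over unit balls $B,B'$. This quantity is symmetric, translation invariant and subadditive in each set. It changes by a bounded factor if the neighborhoods or the balls are enlarged by a bounded factor.

We use two facts from the Appendix. First, if $[a_i,b_i]\subset[0,N]$, $1\le i\le p$, have integer endpoints and disjoint interiors, then iterating Lemma \ref{product} gives
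\begin{equation}\label{eq:product}
r_N(X,Y)\le C^{p+1}\prod_{i=1}^pr_{b_i-a_i}(2^{N-b_i}X,2^{a_i}Y).
\end{equation}
Second, by Lemma \ref{sphere}, if $X$ is porous down to $2^{-L}$ and $S$ is a sphere of radius at most $\Theta$, where $\Theta\ge1$, then
\begin{equation}\label{eq:sphere}
r_L(X,S)\le C\Theta^n2^{-\gamma L},\qquad\gamma=\gamma(n,\nu)>0 .
\end{equation}

\begin{lemma}\label{block}
For every $\delta>0$ the following holds when $K$ is large enough, depending on $\delta$ and the data. Let $N=K^2$, and let $X$ be porous and $Y$ admissible down to $2^{-N}$. Assume that
\begin{equation}\label{eq:short}
\text{for $y\in Y$ and $0\le j\le N$, $B(y,2^{-j})$ meets no sphere of $\cS$ of radius $\ge2^{K-j}$.}
\end{equation}
Then $r_N(X,Y)\le\delta$.
\end{lemma}

\begin{proof}
We may assume that $X$ and $Y$ lie in balls of radius $2$. Let $\|f\|=1$ and $\supp\hat f\subset(2^NY)(1)$. We must bound the norm of $f$ on $X(2^{-N})$.

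\emph{Step 1: a function concentrated near $X$.} Among the shells $X(2^{K-k})\setminus X(2^{-k-2K})$, $K\le k\le N-2K$, there are at least $K/4$ disjoint ones. Choose $k$ such that $f$ has norm $O(K^{-1/2})$ on the corresponding shell, and put $X'=X(2^{-k-2K})$.

Let $\eta\ge0$ be a Schwartz function of integral one with $\supp\hat\eta\subset B(0,1)$. Let $\Psi$ be the convolution of $1_{X(2^{K-k-1})}$ with $2^{nk}\eta(2^k\cdot)$. Then $0\le\Psi\le1$, $\Psi=1+O(2^{-K})$ on $X'$, and $\Psi=O(2^{-K})$ outside $X(2^{K-k})$. Hence
\[
\|\Psi f-1_{X'}f\|\lesssim K^{-1/2}.
\]
Let $g(x)=2^{-nk/2}(\Psi f)(2^{-k}x)$ and $Z=2^{N-k}Y$. It suffices to show that $\|g\|$ is small. We know that
\[
\|g\|\le1,\qquad\supp\hat g\subset Z(2),\qquad\|g_1\|\lesssim K^{-1/2},\quad\text{where }g_1=(1-1_{2^kX'})g .
\]

Fix $m\ge1$ and $\varepsilon>0$. Let $\mathcal R$ be given by Corollary \ref{iterate} with $\sigma=\min(1,\nu_m)/2$, $r_0=\nu/4$, $r_1=\sqrt n$. We assume that $2^K\ge\max\mathcal R$. For $R\in\mathcal R$, let $Z_R$ be the set of $z\in Z$ such that $B(z,R)$ meets a sphere of $2^{N-k}\cS$ of radius $\ge2^mR$.

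\emph{Step 2: frequencies near large spheres.} Let $j=N-k-\log_2R$, so that $K\le j\le N$. By \eqref{eq:short}, the set $2^{k-N}(Z_R(3))$ is covered by the sets $E_L$, $m\le L\le K$, where $E_L$ is the $2^{1-j}$-neighborhood of the union of the spheres of $\cS$ with radius in $[2^{L-j},2^{L-j+1})$. Apply \eqref{eq:product} with the single interval $[j-L,j]$:
\[
r_N(X',E_L)\lesssim r_L(2^{N-j}X',2^{j-L}E_L)\lesssim2^{-\gamma L}.
\]
For the last bound we used (S1) and \eqref{eq:sphere}, noting that $2^{N-j}X'$ lies within $R2^{-2K}\le2^{-L}$ of the porous set $2^{N-j}X$. Summing over $L$, we get
\begin{equation}\label{eq:badfreq}
\|\hat g\|_{L^2(Z_R(3))}\lesssim2^{-\gamma m}+\|g_1\| ,
\end{equation}
with a constant independent of $m,\varepsilon,R,K$.

Take a maximal $1$-separated subset of $Z$. The balls $B(z,3)$ centered at its points cover $\supp\hat g$. Call such a point \emph{bad} if it belongs to more than $J$ of the $2J$ sets $Z_R$, and \emph{good} otherwise. The indicator function of the union of the bad balls is at most $J^{-1}\sum_R1_{Z_R(3)}$. So the bound \eqref{eq:badfreq} also holds on this union.

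\emph{Step 3: the other frequencies.} Let $z$ be good. By (S2), $f_z=e^{-iz\cdot x}g$ has $\sigma$-holes at $J$ scales of $\mathcal R$. Let $G$ be the corresponding Gaussian. Its variance is at most $1$, so $\hat G\gtrsim1$ on $B(0,3)$.

By porosity, every unit lattice cube $Q$ contains a ball $B(x_Q,r_0)$ disjoint from $2^kX'$. On this ball $g=g_1$. We apply Corollary \ref{iterate} centered at $x_Q$, square, and sum over $Q$. Since $\sum_Q\|\langle x-x_Q\rangle^{-n}w\|_{H^{-n}}^2\lesssim\|w\|^2_{H^{-n}}$, we obtain
\[
\|\hat g\|^2_{L^2(B(z,3))}\lesssim\|G*f_z\|^2\lesssim\varepsilon^2\|e^{-iz\cdot x}g\|_{H^{-n}}^2+C_{m,\varepsilon}\|e^{-iz\cdot x}g_1\|^2_{H^{-n}} .
\]
We sum over the good points, using $\sum_z\langle\xi-z\rangle^{-2n}\lesssim1$. With Step 2, this gives
\[
\|g\|\lesssim2^{-\gamma m}+\varepsilon+C_{m,\varepsilon}K^{-1/2}.
\]
Choose $m$ large, $\varepsilon$ small, and then $K$ large.
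\end{proof}

\subsection{The uncertainty principle for the Fourier transform}

\begin{proposition}\label{fourier}
Let $X$ be porous and $Y$ admissible down to $2^{-N}$. Assume that no sphere of $\cS$ of radius $>1$ meets $Y(2^{-N/2})$. Then $r_N(X,Y)\le C2^{-\beta_1N}$, where $C$ and $\beta_1>0$ depend only on the data.
\end{proposition}

\begin{proof}
Let $K$ be large. For $y\in Y$, a \emph{stay} of $y$ is an interval $[a,b]\subset[0,N]$ with integer endpoints and $b-a\ge K$, such that $B(y,2^{-b})$ meets a sphere of $\cS$ with radius in $[2^{-a},2^{1-a})$. By Vitali's lemma we can select disjoint stays of $y$ whose concentric triples cover all stays of $y$. We call this selection the \emph{pattern} of $y$. Let $Y_\pi$ be the set of points with pattern $\pi$.

Suppose that $\pi$ consists of $k\ge0$ intervals, of lengths $L_1,\dots,L_k$. In the part of $[N/2,N]$ outside their triples we can place
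\[
p\ge\frac{N/2-3\sum L_i}{K^2}-2(k+1)
\]
intervals of length $K^2$, with integer endpoints and disjoint interiors. We call them blocks. We apply \eqref{eq:product} to $X$ and $Y_\pi$, with the $k$ stays and the $p$ blocks.

By (S1) and \eqref{eq:sphere}, a stay of length $L_i$ contributes a factor $C2^{-\gamma L_i}$.

A block contributes a factor $\delta$, by Lemma \ref{block}. To check \eqref{eq:short}, let $j$ belong to a block, and suppose that $B(y,2^{-j})$, $y\in Y_\pi$, meets a sphere of radius $\ge2^{K-j}$. Since $j\ge N/2$, this radius is at most $1$. Then $j$ is the right endpoint of a stay of $y$, which is impossible.

Choose $\delta$ so that $C\delta\le1/2$, with $C$ as in \eqref{eq:product}. Take $K$ large enough for Lemma \ref{block}, and with $3/K^2\le\gamma/2$. Then
\[
r_N(X,Y_\pi)\le C2^{-p}\prod_iC2^{-\gamma L_i}\le C'2^{-N/(2K^2)}\prod_iC'2^{-\gamma L_i/2},
\]
with $C'$ independent of $K$. A pattern is determined by stating, for each $a\in\{0,\dots,N-1\}$, whether one of its intervals starts at $a$, and with what length. Therefore
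\[
r_N(X,Y)\le C'2^{-N/(2K^2)}\Big(1+C'\sum_{L\ge K}2^{-\gamma L/2}\Big)^N .
\]
For $K$ large this is at most $C'2^{-N/(4K^2)}$.
\end{proof}

\subsection{The uncertainty principle for the hyperbolic phase}

\begin{proof}[Proof of Theorem \ref{FUP}]
Replace $X$ and $Y$ by maximal $h_1$-separated subsets. These are porous, resp.\ admissible, at all scales in $(0,1]$, since below $h_1$ the required holes exist by separation. Each original neighborhood is covered by $C(h_1/h)^n$ translates of the $h$-neighborhood of the new set. So it is enough to prove that $\|1_{X(h)}\cB_h1_{Y(h)}\|\lesssim h^\beta$ for sets having the two properties at all scales.

By a partition of unity and a similarity, we may assume that $X$ and $Y$ lie in two balls of radius $1/5$ with centers at distance $1$. These reductions change the data only by factors depending on $n$. Let $2^{-N}\le h<2^{1-N}$, and consider the M\"obius maps
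\[
\iota_{y_0}(x)=(2^Nh)^{-1}\partial_y\phi(x,y_0)=\frac{2}{2^Nh}\,\frac{y_0-x}{|y_0-x|^2}.
\]
By Lemma \ref{local}, for integers $0\le a\le b\le\min(2a,N)$ and every $\varepsilon>0$,
\begin{equation}\label{eq:local}
\|1_{X(h)}\cB_h1_{Y(h)}\|\lesssim h^{-\varepsilon}\sup_{y_0\in Y}r_{b-a}(2^{N-b}\iota_{y_0}X,2^aY)+h .
\end{equation}
The sets $\iota_{y_0}X$ are uniformly porous.

Let $\delta>0$ be small, $L=\lfloor\delta N\rfloor$ and $a_0=N-2L$. We split $Y$ into three parts, according to the spheres of $\cS$ which meet $B(y,2^{-a_0-L})$.

\emph{Case 1: none of them has radius $>2^{-a_0}$.} We use \eqref{eq:local} with $[a,b]=[a_0,N]$, and Proposition \ref{fourier}. The bound is $h^{-\varepsilon}2^{-2\beta_1L}+h$.

\emph{Case 2: one of them has radius in $[2^{-a},2^{1-a})$, with $L\le a\le a_0$.} For each $a$ we use \eqref{eq:local} with $b=a+L$, then (S1) and \eqref{eq:sphere}. The total is $N(h^{-\varepsilon}2^{-\gamma L}+h)$.

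\emph{Case 3: one of them has radius $\ge2^{-L}$.} By (S1), only $O(h^{-n\delta})$ spheres occur. Fix one, and include it in a sphere $S$ of dimension $n-1$ with the same radius. We must estimate the operator with $Y$ replaced by $Y_S=Y\cap S(Ch^{1-\delta})$. Write $X=X_1\cup X_2$, where $X_1=X\cap S(h^{2\delta})$ and $X_2=X\setminus X_1$.

For $X_2$ we use \eqref{eq:local} with the roles of $x$ and $y$ exchanged, $a=\lceil N/2\rceil$ and $b=N$. If $x_0\in X_2$, then $\iota_{x_0}S$ is a sphere of radius $O(h^{-2\delta})$, and $\iota_{x_0}Y_S$ lies within $O(h^{1/2})$ of it. By \eqref{eq:sphere}, the sum over all $S$ is $O(h^{\gamma/2-3n\delta-\varepsilon}+h^{1-n\delta})$.

If $X_1$ and $Y_S$ are both nonempty, $S$ has radius $\gtrsim1$, so only boundedly many $S$ occur. The matrix $\partial_x\partial_y\phi$ is a nonzero multiple of the reflection along $x-y$. For $x,y\in S$ this reflection maps $T_yS$ onto $T_xS$. Hence $\phi$ is uniformly nondegenerate on the product of any two hypersurfaces parallel and close to $S$. By H\"ormander's $L^2$ estimate for oscillatory integrals, the kernel of $\cB_h$ defines an operator of norm $O(h^{-n/2}h^{(n-1)/2})$ between them. The Cauchy--Schwarz inequality in the two normal variables gives
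\[
\|1_{X_1(h)}\cB_h1_{Y_S(h)}\|\lesssim h^{-1/2}(h^{2\delta}h^{1-\delta})^{1/2}=h^{\delta/2}.
\]

Choosing $\delta$ and then $\varepsilon$ small, we get a positive power of $h$ in each case.
\end{proof}

\subsection{Structure of the uncontrolled rays and end of proof}

It remains to prove Proposition \ref{geom}. Passing to a subgroup of index two, we may assume that $\Gamma\subset G=SO_0(n+1,1)$. We identify $\Gamma\backslash G$ with the oriented frame bundle. Let $U=\{u_t\}$ be the unipotent subgroup which moves a frame along its unstable horosphere, in the direction of its first vector tangent to that horosphere. Then $gUg^{-1}$ fixes the backward endpoint of the frame $g$.

Call a subgroup $H\ne G$ \emph{special} if it is closed and connected, contains a conjugate of $U$, and $H\cap\Gamma$ is a lattice in $H$. By Lemma \ref{special}, $H$ preserves a proper totally geodesic subspace $\Pi_H$ of dimension at least two, on which $H\cap\Gamma$ acts cocompactly. Put $N(H)=\{g:gUg^{-1}\subset H\}$. For $g\in N(H)$, the backward endpoint of $g$ lies in $\partial\Pi_H$.

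In both parts of the proof we take
\begin{equation}\label{eq:family}
\cS=\{\gamma\,\partial\Pi_{H_i}:\ \gamma\in\Gamma,\ 1\le i\le k\}
\end{equation}
for finitely many special subgroups $H_i$. Such a family satisfies (S1). Indeed, if one of its spheres has radius $\ge r$ and meets $B(y,r)$, the subspace it bounds passes within bounded distance of $(y,r)\in\HH^{n+1}$. These subspaces are the lifts of finitely many compact immersed submanifolds, so a ball of fixed radius meets boundedly many of them.

\begin{proof}[Proof of Proposition \ref{geom}{\rm(i)}]
By time reversal it is enough to treat $Y_w^+$. Let $\cV_i$ be nonempty open sets with closure in $\cU_i$. Let $v(y,r)$ be the downward unit vector at $(y,r)$.

For $v\in W$, the vector $\varphi_j(v)$ is within $O(e^{-j})$ of $v(v^+,c(v)e^{-j})$, where $c$ is continuous and positive. We take $W$ so small that $c$ is close to a constant $c_0$, and set $r_j=c_0e^{-j}$. Then there are $j_0$ and $c_1>0$ such that, for $j_0\le j\le T$,
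\begin{equation}\label{eq:hole}
v(y,r_j)\text{ projects into }\cV_{w_j}\quad\Longrightarrow\quad B(y,c_1r_j)\cap Y_w^+=\emptyset .
\end{equation}
The set $v(\R^n,r_j)$ is an unstable horosphere, with metric $|dy|/r_j$. All unstable horospheres are dense in $SM$. By compactness, every horospherical ball of some fixed radius meets both $\cV_1$ and $\cV_2$. So \eqref{eq:hole} gives porosity.

For (S2) we use the uniform equidistribution theorem of Dani and Margulis \cite[Theorem 3]{dm}, applied to bump functions on $\cV_1$ and $\cV_2$. It provides special subgroups $H_1,\dots,H_k$ and compact sets $C_i\subset N(H_i)$ with the following property. For every $\varepsilon>0$ there is $t_\varepsilon$ such that, if $g$ is at distance at least $\varepsilon$ from $\bigcup\Gamma C_i$, then $\{\Gamma gu_t:0\le t\le t_\varepsilon\}$ passes over both $\cV_1$ and $\cV_2$. Define $\cS$ by \eqref{eq:family}.

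Let $g$ be a frame over $v(y,r_j)$ whose $U$-orbit runs in the direction $e$. Suppose that $g$ is within $\varepsilon$ of some $g'\in\gamma C_i$. The base point of $g'$ is within a fixed distance $D$ of $\gamma\Pi_{H_i}$. Its backward ray ends on the boundary of this subspace, so it stays within distance $D$ of it. Hence the upward ray from $(y,r_j)$ stays within $D+1$ of $\gamma\Pi_{H_i}$, for a time which tends to infinity as $\varepsilon\to0$. It follows that $\gamma\partial\Pi_{H_i}$ meets $B(y,C_2r_j)$, where $C_2$ depends only on $D$. It also follows that its radius is at least $2^{m+2}C_2r_j$, if $\varepsilon=\varepsilon(m)$ is small.

Now let $m,y,r$ be as in (S2), with $r\ge Ce^{-T}$. Choose $j\le T$ with $C_2r_j\le r<3C_2r_j$. If $j<j_0$, the holes exist because $Y_w^+$ is bounded. Otherwise, the hypothesis in (S2) shows that $g$ is at distance at least $\varepsilon(m)$ from $\bigcup\Gamma C_i$, for every $e$. So $v(y+r_jte,r_j)$ projects into $\cV_{w_j}$ for some $|t|\le t_{\varepsilon(m)}$, and \eqref{eq:hole} gives the hole.
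\end{proof}

\begin{proof}[Proof of Proposition \ref{geom}{\rm(ii)}]
We may assume that $\Lambda_\Gamma$ is infinite. We first show that every circle contained in $\Lambda_\Gamma$ lies in a sphere of one fixed family \eqref{eq:family}. For $n=2$ see also \cite{mmo}. We use three results which hold for any discrete $\Gamma$.
\begin{itemize}
\item There is a countable set of special subgroups $H$ such that $\Sigma=\bigcup_H\Gamma\backslash\Gamma N(H)$ carries every $U$-invariant probability measure on $\Gamma\backslash G$ (Ratner \cite{ratner}; see \cite[Section 2]{dm}). Here we use that $\Gamma$ is not a lattice.
\item If $x\notin\Sigma$ and $\varepsilon>0$, then $\Sigma$ has a neighborhood in which every segment $xu_{[0,t]}$ spends a fraction at most $\varepsilon$ of its time \cite[Theorem 1]{dm}.
\item If $U$-ergodic probability measures $\mu_i$ converge to a probability measure $\mu$, then $\supp\mu$ is an orbit of the stabilizer of $\mu$, and $\supp\mu_i\subset(\supp\mu)g_i$ for large $i$, with $g_i\to1$ (Mozes and Shah \cite[Theorem 1.1]{ms}).
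\end{itemize}

By the first two results, every bounded $U$-orbit lies in $\Sigma$. Consider a circle in $\Lambda_\Gamma$. The plane it bounds lies in the convex hull of $\Lambda_\Gamma$, so the horocycles in this plane give bounded $U$-orbits. Thus each point of the circle lies in one of countably many spheres $\partial\Pi_H$, with $H$ special. One of them contains three points of the circle, and hence all of it.

Call a sphere \emph{periodic} if its stabilizer in $\Gamma$ acts cocompactly on the subspace it bounds.Suppose that there are infinitely many maximal periodic spheres $\partial\Pi_i$ which are inequivalent under $\Gamma$. We may assume that all $\Pi_i$ have the same dimension $d\ge2$. The frames adapted to $\Pi_i$ project to a compact set, which carries an $SO_0(d,1)$-invariant ergodic probability measure $\mu_i$. By the Mautner phenomenon $\mu_i$ is $U$-ergodic. All these measures live over the compact convex core, so a subsequence converges to a probability measure $\mu$.

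By the third result, $\supp\mu$ is a finite union of compact sets $\Gamma\backslash\Gamma Hg$ with $H$ special, and for large $i$ the subspace $\Pi_i$ stays within bounded distance of a $\Gamma$-translate of one of the $\Pi_H$. So $\partial\Pi_i$ is contained in a translate of $\partial\Pi_H$, and is equal to it by maximality. This contradicts inequivalence.

Therefore the maximal periodic spheres form finitely many $\Gamma$-orbits. The identity components of their stabilizers in $G$ are special. So they form a family $\cS$ of the type \eqref{eq:family}, and every circle in $\Lambda_\Gamma$ lies in one of them.

We conclude by compactness. Let $y_i\in\Lambda_\Gamma$ and $0<r_i\le1$, and put $D_i(y)=(y-y_i)/r_i$. The points $(y_i,r_i)$ lie within bounded distance of the convex hull. So, along a subsequence, $D_i\gamma_i\to g\in G$ for some $\gamma_i\in\Gamma$, and $D_i\Lambda_\Gamma\to g\Lambda_\Gamma$ in the Hausdorff sense on $S^n$. Since $\Lambda_\Gamma$ has empty interior, this proves porosity.

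If (S2) failed for some $m$, we could choose $(y_i,r_i)$ violating it with $\nu_m=1/i$. Then $g\Lambda_\Gamma$ would contain a full line through the origin. This line would lie in $gS$ for some $S\in\cS$. For large $i$, the sphere $\gamma_iS$ would meet $B(y_i,r_i)$ and have radius at least $2^mr_i$, a contradiction.
\end{proof}

This completes the proofs of Theorems \ref{A}, \ref{B} and \ref{C}.

\appendix

\section{Appendix}\label{appendix}

We prove here the four lemmas quoted above. The first is a continuous version of the submultiplicativity used for discrete Cantor sets in \cite{baker}. It rests on the factorization behind the fast Fourier transform.

\begin{lemma}\label{product}
For all $X,Y\subset\R^n$ and integers $N_1,N_2\ge0$,
\[
r_{N_1+N_2}(X,Y)\le C_n\,r_{N_1}(X,2^{N_2}Y)\,r_{N_2}(2^{N_1}X,Y).
\]
\end{lemma}

\begin{proof}
Let $p$ be a function of the output variable of a kernel and $q$ a function of its input variable, both with values in $[0,1]^n$. Multiplying the kernel by $e^{\pm ip\cdot q}$ changes the operator norm by a factor at most $e^n$, as one sees by expanding the exponential.

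Let $r_N'(X,Y)$ be the supremum, over pairs of unit lattice cubes, of the norm of the matrix $(2^{-nN/2}e^{i2^Nx\cdot y})$. Here $x$ runs over the points of $2^{-N}\Z^n$ in the first cube such that $x+[0,2^{-N})^n$ meets $X$, and similarly for $y$. By translation we may take both unit cubes equal to $[0,1)^n$.

On the small cubes, write the variables as $x+2^{-N}x'$ and $y+2^{-N}y'$. Up to a constant, the kernel of $\mathcal F_N$ becomes the matrix entry times $\exp i(x\cdot y'+x'\cdot y+2^{-N}x'\cdot y')$. By the first observation, $r_N$ and $r_N'$ are comparable.

Let $N=N_1+N_2$. Write $x=x_1+2^{-N_1}x_2$ and $y=y_2+2^{-N_2}y_1$, with $x_i,y_i\in2^{-N_i}\Z^n\cap[0,1)^n$. Then
\[
2^Nx\cdot y=2^{N_1}x_1\cdot y_1+2^Nx_1\cdot y_2+2^{N_2}x_2\cdot y_2+x_2\cdot y_1 .
\]
We drop the last term, at the cost of a factor $e^n$. The remaining matrix is a composition of three maps. The first sends $y_1$ to $x_1$ for each fixed $y_2$, and has norm at most $r'_{N_1}(X,2^{N_2}Y)$. The second is multiplication by $e^{i2^Nx_1\cdot y_2}$. The third sends $y_2$ to $x_2$ for each fixed $x_1$, and has norm at most $r'_{N_2}(2^{N_1}X,Y)$.
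\end{proof}

For the second lemma we recall the following theorem. For each $\alpha\in(n-1,n)$ there is $s\in(\alpha-1,n-1)$ such that every positive measure $\mu$ on a unit ball, with $\mu(B(x,r))\le M_0r^\alpha$ for all $x$ and $r$, satisfies
\begin{equation}\label{eq:averages}
\int_{S^{n-1}}|\hat\mu(t\omega)|^2d\omega\le CM_0\,\mu(\R^n)\langle t\rangle^{-s}.
\end{equation}
It is due to Wolff \cite{wolff} for $n=2$, and to Luc\`a and Rogers \cite{lr} for $n\ge3$. Du and Zhang \cite{duzhang} allow any $s<(n-1)\alpha/n$.

\begin{lemma}\label{sphere}
The estimate \eqref{eq:sphere} holds.
\end{lemma}

\begin{proof}
We may assume that $S$ has dimension $n-1$ and center $0$. Let $R=2^L$, and let $E$ be the intersection of $X(1/R)$ with a unit ball. Applying porosity at successive scales gives
\[
|E\cap B(x,r)|\lesssim R^{\alpha-n}r^\alpha\quad\text{for all }r>0,
\]
for some $\alpha\in(n-1,n)$ depending on $n$ and $\nu$.

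Let $\mathcal A$ be the $1$-neighborhood of $RS$. If $0\le F\le1_E$, integrating \eqref{eq:averages} for $\mu=F\,dx$ over the radii in $\mathcal A$ gives
\[
\|\hat F\|^2_{L^2(\mathcal A)}\lesssim(\Theta R)^{n-1-s}R^{\alpha-n}\|F\|_{L^1}\le\Theta^nR^{\alpha-1-s}\|F\|_{L^1}.
\]
Now let $F\ge0$ be supported in $E$, with $\|F\|_{L^2}=1$. We apply this bound to the $O(L)$ dyadic level sets of $F$ with values between $R^{-n}$ and $R^n$. The part where $F<R^{-n}$ has $L^2$ norm $O(R^{-n})$. The part where $F>R^n$ has $L^1$ norm at most $R^{-n}$. Altogether,
\[
\|\hat F\|_{L^2(\mathcal A)}\lesssim\Theta^{n/2}\big((1+L)R^{(\alpha-1-s)/2}+R^{-n/2}\big).
\]
A complex function is a combination of four nonnegative ones. Since $s>\alpha-1$, the lemma follows.
\end{proof}

The third lemma is a version of the linearization argument of \cite[Section 4]{bd}.

\begin{lemma}\label{local}
The estimate \eqref{eq:local} holds for arbitrary subsets $X,Y$ of two balls of radius $1/5$ with centers at distance $1$.
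\end{lemma}

\begin{proof}
Bound $1_{Y(h)}$ by a function $\theta$ supported in $Y(C2^{-b})$, with $\partial^\alpha\theta=O(2^{b|\alpha|})$. We have $|\partial_y\phi(x,y)-\partial_y\phi(x',y)|\gtrsim|x-x'|$. Integration by parts shows that the kernel of $\cB_h\theta^2\cB_h^*$ is $O(h^\infty)$ when $|x-x'|\ge h^{1-\varepsilon}2^b$. By almost orthogonality, we may restrict $x$ to one ball of this radius.

Next, bound the indicator function of the remaining set of $x$ by a function which is smooth at scale $h2^a$. The same argument restricts $y$ to a ball of radius $h^{-\varepsilon}2^{-a}$. At the cost of a factor $h^{-2n\varepsilon}$, we are reduced to
\[
x\in X(C2^{a-N})\cap B(x_0,C2^{b-N}),\qquad y\in Y(C2^{-b})\cap B(y_0,C2^{-a}),
\]
with $x_0\in X$ and $y_0\in Y$. Throughout, we keep $x$ and $y$ in small fixed neighborhoods of the two original balls.

Up to a function of $x$ and a function of $y$, Taylor's formula gives
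\[
\phi(x,y)/h=2^N(y-y_0)\cdot\iota_{y_0}(x)+O\big(h^{-1}|y-y_0|^2|x-x_0|\big).
\]
The remainder is $O(2^{b-2a})=O(1)$, and so are its derivatives in the variables $2^{N-b}\iota_{y_0}(x)$ and $2^ay$. In these variables, the operator is $\mathcal F_{b-a}$ on a product of balls of bounded radius, with a uniformly smooth amplitude. Expanding the amplitude in a Fourier series and renaming $\varepsilon$, we obtain \eqref{eq:local}.
\end{proof}

The last lemma is standard.

\begin{lemma}\label{special}
Let $\Gamma\subset G$ be discrete, torsion free and without parabolic elements. A special subgroup $H$ preserves a proper totally geodesic subspace of dimension at least two, on which $H\cap\Gamma$ acts cocompactly.
\end{lemma}

\begin{proof}
By \cite[Section 4.4]{cg}, a connected subgroup of $G$ either fixes a point of $\HH^{n+1}\cup\partial\HH^{n+1}$, or preserves a totally geodesic subspace $\Pi$ of dimension $d\ge2$ and contains the corresponding copy of $SO_0(d,1)$.

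In the first case $H$ is amenable, so its lattice $H\cap\Gamma$ is cocompact. This lattice is trivial or generated by a loxodromic element. The orbits of $H$ then stay within bounded distance of a geodesic. This is impossible, since $H$ contains a conjugate of $U$.

In the second case $\Pi$ is proper, because $H\ne G$. The group $H\cap\Gamma$ acts on $\Pi$ as a lattice without parabolic elements, hence cocompactly.
\end{proof}

\end{document}
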